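# A charge statistic for the Kostka–Foulkes polynomials of all classical types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial formula for Lusztig's $q$-weight multiplicities in types $B$, $C$ and $D$, for every rank and every pair of dominant weights. The objects are matrices of signs. The statistic is computed by the Lascoux–Schützenberger charge algorithm with one additional parity rule.

## 1. Introduction

For dominant weights $\lambda,\mu$ of a complex semisimple Lie algebra $\mathfrak g$, Lusztig [Lu] defined
$$K_{\lambda\mu}(q)=\sum_{w}\operatorname{sgn}(w)\,\mathcal P_q\bigl(w(\lambda+\rho)-(\mu+\rho)\bigr),$$
where $w$ runs over the Weyl group and $\mathcal P_q$ counts Kostant partitions by their number of parts. The coefficients are nonnegative for geometric reasons. In type $A$, Lascoux and Schützenberger [LS] explained this in 1978 by the charge statistic. Finding a charge in the other types is a long-standing problem. Lecouvey, Lenart and Schultze [LLS] proposed a new, conditional model in type $A$ in the hope of reaching the classical types.

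**Previous results in types $B$, $C$, $D$.**

- Lecouvey [Lec] conjectured a charge in type $C$. Charge formulas are known for one-row shapes [DGT] and for $C_2$ [PT].
- The case $\mu=0$ was solved in [LL] and [JK].
- Choi, Kim and Lee [CKL] gave positive formulas in type $C$, and in type $B$ for spin weights, using energy functions of Kirillov–Reshetikhin crystals.
- Gerber, Ion, Lecouvey and Lenart [GILL] equated energy generating functions with $q$-weight multiplicities indexed by integer or half-integer partitions, in types $B$, $C$ and $D$. In type $B$ their identities need unequal parameters: $(-q,q^2)$ for integer weights and $(q,q^2)$ for spin weights.

**What is new.** Theorem A in §2 is one explicit rule for all dominant weights in types $B$, $C$ and $D$.

1. It covers type $B_m$ with integer weights, that is, all representations of $SO(2m+1)$. The results above leave this case open.
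2. In type $D_m$, let $\bar\lambda$ be $\lambda$ with its last sign changed. The Koornwinder specialization to $D_m$ sees only $K_{\lambda\mu}+K_{\bar\lambda\mu}$ when $\lambda\ne\bar\lambda$. Our rule gives each term separately.
3. The rule needs no $R$-matrix, energy function or quantum Bruhat graph. For spin weights it is exactly half the ordinary charge of a word.

Together with [LS], this gives a charge in every classical type. We do not obtain an explicit rule in the exceptional types. Theorem B in §7 shows, non-constructively, that a formula of the shape proposed in [LLS] exists in every type.

**Sources of the method.** The use of Mimachi's identity comes from [GILL]. Split columns and halved charge appear in [Len, LeS], and related queueing models in [MV]. Sections 3 and 4 are a self-contained twisted variant of the semi-infinite standard monomial theory of [KNS, Is]. The shift in Proposition 8, which gives type $B$, is analogous to Rains's difference operators [Ra].

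## 2. The rule

### Rows and pairs

A *row* is a vector $a\in\{+1,0,-1\}^N$. Its *holes* are the positions of its zeros, and its *size* is the number of nonzero entries. We identify $a$ with the set of *letters* $\{j:a_j=1\}\cup\{\bar j:a_j=-1\}$.

For two rows $\ell,r$ with the same holes, put $n_j=\frac12\sum_{i\le j}(r_i-\ell_i)$. The pair $(\ell,r)$ is *admissible* if all $n_j\ge0$, if $n_j=0$ at each hole $j$, and if $n_N$ satisfies a condition that depends on a *mode*:

- in the *even* mode, $n_N$ is even;
- in the *free* mode, $n_N$ is arbitrary;
- in the *closed* mode, $n_N=0$.

Integer weights use the even mode, and spin weights use the free mode. The closed mode appears only in the proof.

### Tableaux

Let $\mathfrak g=\mathfrak{so}_M$ or $\mathfrak{sp}_M$, and $m=\lfloor M/2\rfloor$. Let $\lambda,\mu$ be dominant weights, in the usual coordinates, with $\lambda-\mu$ in the root lattice. (Otherwise $K_{\lambda\mu}=0$.) Let $\lambda^\circ$ be the partition with parts $\lfloor|\lambda_i|\rfloor$, and choose $N\ge\max(2,\lambda_1^\circ,\mu_1^\circ)$. Put
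$$\lambda^*_j=\#\{i\le m:\lambda_i^\circ\le N-j\}\quad(1\le j\le N),\qquad k_i=N-\mu^\circ_{m+1-i},\qquad \omega=(\tfrac12,\dots,\tfrac12).$$
Let $\hat\lambda=\lambda^*$ if $M$ is even, and $\hat\lambda=\lambda^*+\omega$ if $M$ is odd. For $v\in\mathbb R^N$, let $v^+$ be the decreasing rearrangement of $|v_1|,\dots,|v_N|$.

Let $\mathcal T(\lambda,\mu)$ be the set of $M\times N$ matrices whose rows $c_1,\dots,c_M$ satisfy the following conditions.

- **(T1)** If $M$ is odd, then $c_1=(+,\dots,+)$. The last $2m$ rows form consecutive admissible pairs of sizes $k_1\ge\dots\ge k_m$.
- **(T2)** Every partial sum $v=c_1+\dots+c_t$ satisfies
  - $v_1\ge\dots\ge v_{N-1}\ge|v_N|$, for $\mathfrak{so}_M$ with integer weights;
  - $v_1\ge\dots\ge v_N\ge0$, for $\mathfrak{so}_M$ with spin weights;
  - $0\ge v_1\ge\dots\ge v_N$, for $\mathfrak{sp}_M$.
- **(T3)** $\frac12(c_1+\dots+c_M)^+=\hat\lambda$.
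- **(T4)** (Only in type $D$ with integer weights.) The first nonzero entry of the last column, if any, is $+$. If $\lambda_m\mu_m<0$, such an entry exists.

### Charge

Place the letters on a circular one-way road:
$$\bar1\to\bar2\to\dots\to\bar N\to N\to\dots\to2\to1\to\bar1 .$$
*Gate* $0$ is the edge $1\to\bar1$. For $1\le j\le N$, gate $j$ is the edge arriving at the letter $j$.

Suppose cars stand on the letters of a row $a$, and $c$ is a row of at least the same size. We *park the cars in $c$* as follows.

- **(P1)** Each car in turn drives to the first vacant letter of $c$, which may be its starting letter, and parks there.
- **(P2)** (Even mode only.) Call gate $j$ *odd* for $(a,c)$ if $\prod_{i>j}a_ic_i=-1$. While some odd gate has not been crossed during this parking, the last parked car before that gate drives on to the next vacant letter of $c$. This may take a full lap.

By Lemma 3, the final positions and the numbers of crossings do not depend on the order of the moves.

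The *finish line* is gate $0$ for $\mathfrak{so}_M$ and gate $N$ for $\mathfrak{sp}_M$. If $c_t$ has size $k$, put $k$ cars on the first $k$ letters of $c_1$ after the finish line, and park them successively in $c_2,\dots,c_t$. Let $\operatorname{ind}(t)$ be the total number of times they cross the finish line. Define
$$\operatorname{ch}(T)=\tfrac12\sum_{t}\operatorname{ind}(t).$$

**Theorem A.** *In types $B_m$, $C_m$ and $D_m$, for all dominant $\lambda,\mu$ with $\lambda-\mu$ in the root lattice,*
$$K_{\lambda\mu}(q)=\sum_{T\in\mathcal T(\lambda,\mu)}q^{\operatorname{ch}(T)} .$$

**Examples.** Take $N=2$.

(1) Type $B_2$, $\lambda=(2,2)$, $\mu=0$. We get $q^2+q^4+q^6$. Rule (P2) is used in the second tableau.

| $c_1$ | $c_2,c_3$ | $c_4,c_5$ | indices | charge |
|---|---|---|---|---|
| $++$ | $++,\ ++$ | $--,\ --$ | $0,0,0,2,2$ | 2 |
| $++$ | $+-,\ +-$ | $-+,\ -+$ | $0,1,1,3,3$ | 4 |
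| $++$ | $--,\ ++$ | $--,\ ++$ | $0,2,2,4,4$ | 6 |

(2) Type $D_4$, $\lambda=(1,1,0,0)$, $\mu=0$. Each pair is a repeated row $(+,\pm)$. The four second signs are $({+}{+}{+}{-})$, $({+}{+}{-}{+})$, $({+}{-}{-}{-})$ or $({+}{-}{+}{+})$. The charges are $1,3,3,5$, the exponents of $D_4$.

(3) Type $D_3$, $\lambda=(2,2,1)$, $\mu=(1,1,1)$. Each pair is a repeated letter. The tableaux are $(1,1,\bar1)$, $(1,\bar1,1)$ and $(1,2,\bar2)$, giving $q+q^2+q^3$. For $\bar\lambda$ only the last survives, giving $q^3$.

**Relation to ordinary charge.** For each of the letters $\bar1,\dots,\bar N,N,\dots,1$ in turn, list in increasing order the numbers of the rows containing it. Let $w(T)$ be the reverse of the resulting word. In the free mode the cars trace the standard subwords of $w(T)$. So for spin weights, $\operatorname{ch}(T)$ is half the Lascoux–Schützenberger charge of $w(T)$.

## 3. An order on wound rows

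In §§3–5, fix $N$ and a mode, with $N\ge2$ in the even mode. Work in $\mathbb R^N\oplus\mathbb R\delta$, with $\delta$ orthogonal to everything. Put $\alpha_0=\delta-2\epsilon_1$ and $\alpha_i=\epsilon_i-\epsilon_{i+1}$ for $0<i<N$. In the even, free and closed modes respectively, put
$$\alpha_N=\epsilon_{N-1}+\epsilon_N,\qquad \epsilon_N,\qquad 2\epsilon_N .$$
These are the simple roots of an affine root system. Its real roots are $\pm\epsilon_i\pm\epsilon_j+n\delta$ for $i\neq j$ and $\pm2\epsilon_i+(2n+1)\delta$, together with $\pm\epsilon_i+n\delta$ in the free mode and $\pm2\epsilon_i+2n\delta$ in the closed mode.

The group $W=\langle s_1,\dots,s_N\rangle$ has type $D_N$, $B_N$, $C_N$ respectively. Let $\sigma$ change the sign of the last coordinate. In the even mode, $s_N=\sigma s_{N-1}\sigma$.

A *wound row* is $A=a+d\delta$, where $a$ is a row and $d\in\mathbb Z$ is the *winding*. For $0\le j\le N$ put
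$$h_j^+(A)=d+\#\{i\le j:a_i=1\},\qquad h_j^-(A)=d-\#\{i\le j:a_i=-1\}.$$
For $A,B$ of equal size, the *flow* from $A$ to $B$ is $\phi_j^\pm=h_j^\pm(B)-h_j^\pm(A)$. The two signs give the same value for $j=0$ and for $j=N$.

Write $\phi_j^+$ on gate $j$, and $\phi_j^-$ on the edge $\bar j\to\overline{j+1}$. At each letter $p$, outflow minus inflow is then $[p\in a]-[p\in b]$. Also, $\phi_j^+-\phi_j^-$ is the number of holes of $b$ beyond $j$ minus the number of holes of $a$ beyond $j$. Hence:

$(*)$ If the flow is nonnegative, $\phi_j^+=0$, and $a$ has no hole beyond $j$, then $\phi_j^-=0$, $b$ has no hole beyond $j$, and $(-1)^{\phi_N}=\prod_{i>j}a_ib_i$.

Write $A\le B$ if the flow is nonnegative and, in the even mode, the following two conditions hold.

- **(O1)** If $\phi_j^+=0$ and $a$ has no hole beyond $j$, then $\phi_N$ is even.
- **(O2)** If the size is $N$, then $\phi_N$ is even.

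By $(*)$, condition (O1) says that the flow is positive at each gate that is odd for $(a,b)$. Flows are additive, so $(*)$ also shows that $\le$ is transitive.

**Lemma 1.** *In the even mode, $\sigma$ preserves $\le$ and admissibility.*

*Proof.* Let $A\le B$. Applying $\sigma$ changes only $\phi_N$. Its new value is
$$\phi_N+a_N-b_N=\phi^+_{N-1}+[b_N=-1]-[a_N=-1]=\phi^-_{N-1}-[b_N=1]+[a_N=1].$$
This is negative only if $\phi^\pm_{N-1}=0$, $a_N=-1$ and $b_N=1$, which (O1) forbids. If $a_Nb_N\ne0$, the parity of $\phi_N$ is unchanged. So (O1) and (O2) persist.

In an admissible pair with $\ell_N\ne r_N$, the number $n_{N-1}$ is odd. So both $n_{N-1}\pm1$ are even and nonnegative. ∎

Fix $i\in\{0,\dots,N\}$, and call $\langle A,\alpha_i^\vee\rangle$ the *slope* of $A$. Let $A^\uparrow$ and $A^\downarrow$ be the elements of $\{A,s_iA\}$ with slope $\ge0$ and $\le0$ respectively.

**Lemma 2.** *We have $A^\downarrow\le A^\uparrow$. If $A\le B$, then $A^\uparrow\le B^\uparrow$ and $A^\downarrow\le B^\downarrow$.*

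*Proof.* By Lemma 1 we may assume $i<N$ in the even mode. Then $s_i$ changes only $h_i^\pm$, and the first claim is immediate. The map $A\mapsto-A$ reverses the order and exchanges the arrows, so it suffices to treat $\uparrow$.

For $0<i<N$,
$$h_i^+(A^\uparrow)=\min\bigl(h_{i-1}^+(A)+1,\ h_{i+1}^+(A)\bigr),\qquad h_i^-(A^\uparrow)=\min\bigl(h_{i-1}^-(A),\ h_{i+1}^-(A)+1\bigr).$$
For $i=0$ we have $h_0^\pm(A^\uparrow)=h_1^+(A)$. For $i=N$ we have $h_N^-(A^\uparrow)=h_{N-1}^-(A)$. So the new flow is nonnegative.

In the even mode, only (O1) at $j=i$ remains to be checked. Replace $A,B$ by $A^\uparrow,B^\uparrow$. Suppose that $\phi_i^+=0$ and that $a$ has no hole beyond $i$. If $\phi_{i+1}^+=0$, apply (O1) at $i+1$. Otherwise $b_{i+1}=1$. Since $B$ has slope $\ge0$, this forces $i>0$ and $b_i=1$. Then $0\le\phi_{i-1}^+=[a_i=1]-1$, so (O1) applies at $i-1$. ∎

Park the cars of $A$ in a row $c$. Let $\operatorname{park}(A,c)$ be the set of occupied letters, with winding equal to that of $A$ plus the number of crossings of gate $0$. The next lemma is a least action principle, as in the theory of sandpiles.

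**Lemma 3.** *Parking terminates, and $\operatorname{park}(A,c)$ is the least element of $\{B'\ge A: b'\subseteq c\}$.*

*Proof.* The set is nonempty, as one sees by taking a large winding of suitable parity. Let $B'$ belong to it, and let $\psi$ be the flow from $A$ to $B'$. In the even mode, $\psi$ is positive at each gate $j$ that is odd for $(a,c)$. Indeed, otherwise $(*)$ shows that $b'$ agrees with $c$ beyond $j$, contradicting (O1).

Let $\phi(e)$ be the number of crossings of the edge $e$ so far. We show by induction that $\phi\le\psi$ at all times. Suppose a car is about to leave the letter $p$ along $e$. Let $e'$ be the edge entering $p$, and let $n$ be the number of cars now at $p$. Then
$$(\psi-\phi)(e)=(\psi-\phi)(e')+n-[p\in b'].$$
If the car leaves because it cannot park at $p$, then $n>[p\in c]$, so the right side is positive.

Otherwise it leaves because of an uncrossed odd gate $j$, and all cars are parked. By $(*)$, every letter of $c$ in a position beyond $j$ is occupied. So $p$ is the last letter of $c$ before the gate. Hence $\psi-\phi$ is constant from $e$ to the gate, where it is positive. This completes the induction and proves termination.

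Let $B=\operatorname{park}(A,c)$. The final $\phi$ is the flow from $A$ to $B$, and (P2) ensures (O1). Suppose (O2) fails. Then (O1) gives $\phi_j^-=\phi_j^+\ge1$ for all $j$, so $B-\delta\ge A$. This contradicts $\phi\le\psi$ for $B'=B-\delta$. Thus $A\le B$.

Finally, $\psi-\phi\ge0$, no gate is odd for two subsets of $c$, and (O2) follows by subtraction. So $B\le B'$. ∎

## 4. Demazure recursion

Fix sizes $N\ge k_1\ge k_2\ge\cdots$, with conjugate partition $\nu$. Rows of size $0$ contribute nothing and are discarded. Fix $\gamma\in\{0,1,2\}$. When $\gamma>0$, we exclude the closed mode and use only the indices $i\ge1$.

An *array* consists of a *prefix* of $\gamma$ rows of size $N$, followed by admissible pairs of sizes $k_1,k_2,\dots$. If $\gamma=2$, the prefix must also be an admissible pair. A *word* $T=(C_1,C_2,\dots)$ is an array with windings that are equal within each pair and zero on the prefix. The weight of a word or array is half the sum of its rows.

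Put $e^{\epsilon_j}=y_j$ and $e^\delta=q$, and define
$$\pi_ig=\frac{g-e^{-\alpha_i}s_ig}{1-e^{-\alpha_i}}.$$

### Root operators

Fix $i$, and let $x,x'$ be the slopes of an admissible pair. They have the same parity. For $0<i<N$,
$$x'-x=2(2n_i-n_{i-1}-n_{i+1}).\tag{1}$$
If the slopes are odd, then $x\ge x'$. For $0<i<N$ this follows from (1), since a hole at $i$ or $i+1$ forces $n_i=0$. For $i=0$ it follows from $n_1\ge0$. For $i=N$ it follows from $n_N=0$ in the closed mode, and from Lemma 1 in the even mode. In the free mode the slopes for $i=N$ are even.

A *unit* of sign $\pm$ is either a row of slope $\pm2$ or a pair with slopes $\pm(1,1)$. Match positive units with later negative units, as opening and closing brackets. Regard the two rows of a pair with slopes $(1,-1)$ as matched with each other. The unmatched units read $-\cdots-+\cdots+$.

The lowering operator applies $s_i$ to the first unmatched positive unit. The raising operator applies $s_i$ to the last unmatched negative unit. These are Littelmann's root operators [Li] on the path with steps $C_t/2$, whose local minima are integers.

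These operators preserve words. Reflecting a two-row unit either changes the sign of a column where $\ell=r$, or exchanges such a column with an adjacent hole. This preserves admissibility and the equality of windings.

Reflecting a single row changes only $n_i$, and involves no hole. The reflected unit is still unmatched, so the new slopes are not $(2,-2)$. By (1), the integer $n_i$ is then at least $-\frac12$, hence nonnegative. For $i=N$, use $x'-x=4(n_N-n_{N-1})$ in the free mode, and conjugate by $\sigma$ in the even mode.

### Standard words

A *flag* is a sequence $X=(X_1,\dots,X_N)$ of wound rows of sizes $1,\dots,N$ with nested sets of letters. Nested rows never pair with a root with opposite signs. So $X^\uparrow$ and $X^\downarrow$, defined termwise, are flags, each equal to $X$ or $s_iX$.

A word is *$X$-standard* if for each $k$ there is a chain
$$X_k\le B_1\le B_2\le\cdots$$
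of wound rows of size $k$, indexed by the rows of size at least $k$, such that $b_t\subseteq c_t$, and $B_t=C_t$ when $C_t$ has size $k$. Let $\mathcal S_X$ be the set of $X$-standard words.

Consider an array, and if $\gamma>0$ assume $X_N\le c_1$. Its *minimal word* is obtained as follows. For each $k$, park $X_k$ successively in $c_1,c_2,\dots$, and give the rows of size $k$ the resulting windings. If $k=N$ and $\gamma>0$, start from $c_1$ instead of $X_N$.

An admissible pair satisfies $\ell\le r$, since its flow is $\phi^\pm_j=n_j$. So by Lemma 3 its two rows receive the same winding. Let $f_X^\gamma$ be the sum of $e^{\operatorname{wt}T}$ over the minimal words.

**Lemma 4.** *We have $\sum_{T\in\mathcal S_X}e^{\operatorname{wt}T}=Z(q)f_X^\gamma$, for a nonzero power series $Z(q)$ independent of $X$. The same holds array by array.*

*Proof.* By Lemma 3 and transitivity, the terms of a chain that lie in rows of size greater than $k$ can be replaced by those obtained by parking. For a row of size $k$, the condition $B_{t-1}\le C_t$ says that $C_t-\operatorname{park}(B_{t-1},c_t)$ is a nonnegative multiple of $\delta$. The multiple must be even when (O2) applies.

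So the standard words over an array arise from the minimal word by adding excess windings to the pairs. For each size, the excesses form an arbitrary weakly increasing sequence of nonnegative integers, even when (O2) applies. Let $Z(q)$ be their generating function. ∎

**Proposition 5.** *The set $\mathcal S_{X^\downarrow}$ is a union of $i$-strings, and $f^\gamma_{X^\downarrow}=\pi_if_X^\gamma$.*

*Proof.* Let $T_0,\dots,T_l$ be a string, where $T_j$ has $j$ unmatched negative units. Suppose $T_j\in\mathcal S_X$. We claim:

- (a) the whole string lies in $\mathcal S_{X^\downarrow}$;
- (b) $T_0\in\mathcal S_{X^\uparrow}\subseteq\mathcal S_X$;
- (c) if $j\ge1$, the whole string lies in $\mathcal S_X$.

Fix $k$ and a chain $(B_t)$ for $T_j$. A *block* is a maximal interval of rows running from an opening bracket to its partner. To get a chain for $T_{j'}$, keep $B_t$ inside the blocks. Outside the blocks, use $B_t^\downarrow$ up to and including the last unmatched negative unit of $T_{j'}$, and use $B_t^\uparrow$ afterwards.

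The required containments hold, because a row outside the blocks either lies in an unmatched unit or is fixed by $s_i$. A block starts with a row of positive slope, where $B_t=B_t^\uparrow$. It ends with a row of negative slope, where $B_t=B_t^\downarrow$. So each link of the new chain is either unchanged or of type $(\downarrow,\downarrow)$, $(\downarrow,\uparrow)$ or $(\uparrow,\uparrow)$. It holds by Lemma 2.

The new first term is at least $B_1^\downarrow\ge X_k^\downarrow$, which proves (a). If $j'=0$, it is $B_1^\uparrow\ge X_k^\uparrow$, which proves (b). If $j,j'\ge1$, we may instead keep the old chain up to and including the first unmatched unit, where $B_t=B_t^\downarrow$. Together with (b), this proves (c).

Thus a string meets $\mathcal S_X$ in nothing, in $T_0$ alone, or entirely. By (a), and by (b) applied to $X^\downarrow$, the set $\mathcal S_{X^\downarrow}$ is the union of the strings that meet $\mathcal S_X$. The operator $\pi_i$ sends both $e^{\operatorname{wt}T_0}$ and the character of the string to the character of the string. Now use Lemma 4. ∎

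Let $U$ be the flag with $U_k=\{N,N-1,\dots,N-k+1\}$ and zero windings. Let $w_0$ be the longest element of $W$. Put
$$f=f_U^0,\qquad F=\pi_{w_0}(y^{\gamma\omega}f).$$
For $0\le i<N$ we have $U=U^\downarrow$, so $\pi_if=f$. In the variables $z_j=q^{-1/2}y_j$, the roots $\alpha_0,\dots,\alpha_{N-1}$ form a simple system of type $C_N$. Its dominant chamber is $0\ge v_1\ge\dots\ge v_N$. Write $\chi^C$ for its irreducible characters, indexed by partitions, and $\chi$ for those of the system $\alpha_1,\dots,\alpha_N$.

**Proposition 6.**

*(a) Assume $k_1<N$ if the mode is even and $\gamma=0$. Then*
$$F=\sum_Tq^{\operatorname{ch}T}\chi_{\operatorname{wt}T}(y).$$
*The sum is over arrays whose prefix rows are $(+,\dots,+)$ and whose partial sums are $W$-dominant. The finish line is gate $0$.*

*(b) We have*
$$q^{-|\nu|/2}f=\sum_Tq^{\operatorname{ch}T}\chi^C_{(\operatorname{wt}T)^+}(z).$$
*The sum is over arrays without prefix whose partial sums satisfy $0\ge v_1\ge\dots\ge v_N$. The finish line is gate $N$.*

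*Proof.* We use Littelmann's character formula [Li]: a finite set of paths with integral local minima and endpoints, stable under the root operators of a finite root system, has character equal to the sum of the irreducible characters at the endpoints of its dominant paths. We apply it to each connected component of a set of standard words.

(a) The only row of winding zero that is $\ge U_N$ is $U_N$ itself. Hence $f_U^\gamma=y^{\gamma\omega}f$. Proposition 5 gives $F=f_L^\gamma$, where $L$ is the antidominant flag in the orbit $WU$. It also shows that $\mathcal S_L$ is stable under the operators with $i\ge1$. By Lemma 4, $F$ is the sum of $q^{\frac12\sum d_t}\chi_{\operatorname{wt}T}$ over the dominant arrays that have a minimal word, with $d_t$ its windings.

A dominant first prefix row is $U_N$ or, in the even mode, $\sigma U_N$. Since $L_N\le U_N$, condition (O2) excludes $\sigma U_N$. If $\gamma=2$, admissibility then forces $c_2=U_N$.

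If $k<N$ or the mode is not even, then $L_k=\{\bar1,\dots,\bar k\}$. Parking $L_k$ in $c_1$ fills the first $k$ letters without crossing gate $0$. In the remaining case the cars start on the prefix. So $d_t=\operatorname{ind}(t)$.

(b) Apply the same formula to $\mathcal S_U$, with $0\le i<N$. The first row of a dominant array has only barred letters. Parking $U_k$ in it fills its first $k$ letters, and crosses every gate except gate $N$. Hence a row $C_t$ of size $k$ in the minimal word has $h_N^+(C_t)=k+\operatorname{ind}(t)$. This gives $e^{C_t}=z^{c_t}q^{\operatorname{ind}(t)+k/2}$, and (b) follows. ∎

## 5. Orthogonality

Let $\Theta=\prod_{\alpha}(1-e^\alpha)$, the product over the positive real affine roots. Let $\langle g,h\rangle$ be the constant term in $y$ of $gh\Theta$, as a formal series in $q$. The reflection $s_i$ preserves constant terms and permutes the positive roots other than $\alpha_i$. So, whenever the exponents of $g$ and $h$ pair integrally with $\alpha_i^\vee$,
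$$\langle\pi_ig,h\rangle=\tfrac12\operatorname{CT}\bigl(\pi_ig\cdot\pi_ih\cdot(1-e^{-\alpha_i})\Theta\bigr)=\langle g,\pi_ih\rangle.\tag{2}$$

**Proposition 7.** *If $\eta\in\mathbb Z^N$ and $\|\eta\|<\|\nu\|$, then $\langle f,y^\eta\rangle=0$.*

*Proof.* Put $\tilde\nu=\sum_iU_{k_i}$, which is $\nu$ reversed. For an integer $R>0$, the translation $\tau(v)=v+2R(v,\tilde\nu)\delta$ lies in the affine Weyl group. Choose a reduced word $\tau=s_{i_l}\cdots s_{i_1}$.

Each positive root $\beta=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ has $\tau\beta<0$. So $(\beta,\tilde\nu)<0$, and hence $(\beta,U_k)\le0$ for all $k$. Thus $U$ is reached from $\tau U$ by operations $\downarrow$, and $f=\pi_{i_1}\cdots\pi_{i_l}f^0_{\tau U}$. The flag $\tau U$ differs from $U$ only in its windings, so $f^0_{\tau U}=q^{2R\|\nu\|^2}f$. By (2),
$$\langle f,y^\eta\rangle=q^{2R\|\nu\|^2}\langle f,\pi_{i_l}\cdots\pi_{i_1}y^\eta\rangle .$$

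The exponents of $\pi_{i_l}\cdots\pi_{i_1}y^\eta$ lie in the convex hull of the points $w\eta$ with $w\le\tau$ in Bruhat order. For $v\in\mathbb R^N$, write the $\delta$-coefficient of $wv$ as $(v,g_w)$.

We claim that $\|g_w\|$ increases weakly along Bruhat order. Let $\beta=\bar\beta+n\delta$ be a positive root with $w\beta>0$, and let $n'=n+(\bar\beta,g_w)\ge0$. Then $g_{ws_\beta}=g_w-n'\bar\beta^\vee$, so
$$\|g_{ws_\beta}\|^2-\|g_w\|^2=4nn'/\|\bar\beta\|^2\ge0 .$$
This proves the claim, and gives $\|g_w\|\le2R\|\nu\|$ for $w\le\tau$.

Since $f$ and $\Theta$ contain no negative powers of $q$, the order of $\langle f,y^\eta\rangle$ in $q$ is at least $2R\|\nu\|(\|\nu\|-\|\eta\|)$. Let $R\to\infty$. ∎

Write $\xi\preceq\zeta$ if $\xi_1+\dots+\xi_j\le\zeta_1+\dots+\zeta_j$ for all $j$. We have $(v+v')^+\preceq v^++v'^+$. For partitions, $\xi\prec\zeta$ implies $\|\xi\|<\|\zeta\|$. From now on, $\zeta=\nu+\gamma\omega$.

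**Proposition 8.** *Let $g(y)$ be $W$-invariant. Suppose all its exponents $\eta$ lie in $\zeta+\mathbb Z^N$ and satisfy $\eta^+\prec\zeta$. Then $\langle F,g\rangle=0$.*

*Proof.* Let $\pi'$ be the Demazure operator of the longest element of $\langle s_0,\dots,s_{N-1}\rangle$. Since $\pi'f=f$, equation (2) gives
$$\langle F,g\rangle=\langle f,y^{\gamma\omega}g\rangle=\langle f,\pi'(y^{\gamma\omega}g)\rangle .$$
The Weyl vector of this system of type $C_N$ is $\rho'=(-1,-2,\dots,-N)$. By Weyl's formula, $\pi'y^{\eta+\gamma\omega}$ is either zero or, up to sign and a power of $q$, the character $\chi^C_\xi(z)$, where
$$\xi+\rho'^+=(\eta+\gamma\omega+\rho')^+\preceq\eta^++(\gamma\omega+\rho')^+ .$$
Because $\gamma\le2$, we have $(\gamma\omega+\rho')^+=\rho'^+-\gamma\omega$. So $\xi\preceq\eta^+-\gamma\omega\prec\nu$. All weights of $\chi_\xi^C$ are therefore shorter than $\nu$, and Proposition 7 applies. ∎

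Let $m_\kappa$ be the orbit sum of $y^\kappa$ under all signed permutations. Let $\Delta$ be an invariant weight on the torus that is bounded and positive almost everywhere. Let $P_\kappa[\Delta]$ be the unique polynomial $m_\kappa+\sum_{\xi\prec\kappa}u_\xi m_\xi$ orthogonal to all $m_\xi$ with $\xi\prec\kappa$. With $(y;q)=\prod_{n\ge0}(1-q^ny)$ and $0\le q<1$, put
$$\Delta_\theta=\Bigl|\prod_{i<j}(y_iy_j;q)(y_i/y_j;q)\prod_j\theta(y_j)\Bigr|^2 .$$
In the even, free and closed modes respectively, let
$$\theta(y)=(qy^2;q^2),\qquad (y;q)(qy^2;q^2),\qquad (y^2;q).$$

Keep the assumption of Proposition 6(a). Put $\tilde F=F+\sigma F$ if the mode is even and $\gamma>0$, and $\tilde F=F$ otherwise.

In the even mode with $\gamma=0$, the map $\sigma$ fixes $L_k$ for all $k\le k_1$. By Lemmas 1 and 3, it then preserves charge. So $\tilde F$ is invariant under all signed permutations in every case.

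**Corollary 9.** *We have*
$$\tilde F=P_\zeta[\Delta_\theta]\quad(\gamma=0,2),\qquad\tilde F=\prod_j(y_j^{1/2}+y_j^{-1/2})\cdot P_\nu[\Delta_{(1+y)\theta}]\quad(\gamma=1).$$
*In the even mode, $q^{-|\nu|/2}f=P_\nu[\Delta_{(z^2;q^2)}]$ in the variables $z$.*

*Proof.* Each array in Proposition 6(a) has $(\operatorname{wt}T)^+\preceq\zeta$. Equality forces every row to be $(+,\dots,+,0,\dots,0)$. (The weight $\sigma\zeta\ne\zeta$ is excluded in the even mode by the prefix.) This array has charge $0$. So $\tilde F=m_\zeta+$ lower terms.

For $W$-invariant $g,h$, symmetrizing gives $\langle g,h\rangle=|W|^{-1}\operatorname{CT}(gh\Delta_\theta)$. Now apply Proposition 8. If $\gamma=1$, use also that $\prod_j(y_j^{1/2}+y_j^{-1/2})\,m_\kappa=m_{\kappa+\omega}+$ lower terms.

The last claim follows in the same way from Propositions 6(b) and 7. The leading array now has rows $(0,\dots,0,-,\dots,-)$. Symmetrizing $\Theta$ over $\langle s_0,\dots,s_{N-1}\rangle$ gives the stated weight in $z$. ∎

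## 6. Proof of Theorem A

We use two published results.

**Hall–Littlewood polynomials** ([Ka], [Mac, §10]). The Hall–Littlewood polynomials $\mathsf P_\mu(x;q)$ of $\mathfrak g$ are unitriangular in the orbit sums. They are pairwise orthogonal for the weight $\prod_\alpha(1-x^\alpha)/(1-qx^\alpha)$, the product over all roots. The irreducible characters are $\mathsf P_\lambda(x;0)=\sum_\mu K_{\lambda\mu}(q)\mathsf P_\mu(x;q)$.

**Mimachi's identity** ([Mi, Theorem 2.1]). The Koornwinder polynomial $P_\kappa(x;\mathbf t\,|\,p,q)$ is $P_\kappa[\Delta]$ for
$$\Delta=\Bigl|\prod_i\frac{(x_i^2;p)}{\prod_{n=1}^4(t_nx_i;p)}\prod_{i<j}\frac{(x_ix_j;p)(x_i/x_j;p)}{(qx_ix_j;p)(qx_i/x_j;p)}\Bigr|^2 .$$
These polynomials satisfy
$$\prod_{i=1}^m\prod_{j=1}^N(x_i+x_i^{-1}-y_j-y_j^{-1})=\sum_{\kappa\subseteq(N^m)}(-1)^{|\kappa^*|}P_\kappa(x;\mathbf t\,|\,p,q)\,P_{\kappa^*}(y;\mathbf t\,|\,q,p).$$

Replace $y$ by $-y$, and let $p,t_3,t_4\to0$. We may take $1\ge t_1\ge0\ge t_2\ge-1$ and $0\le q<1$. Indeed, the weights stay bounded and their limits are positive almost everywhere, so the polynomials converge. We get
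$$\prod_{i,j}(x_i+x_i^{-1}+y_j+y_j^{-1})=\sum_\kappa H_\kappa(x;q)\,Q_{\kappa^*}(y;q).\tag{3}$$
Here $Q_\kappa=P_\kappa[\Delta_\vartheta]$ with $\vartheta(y)=(y^2;q)/\bigl((-t_1y;q)(-t_2y;q)\bigr)$, and $H_\kappa$ corresponds to the weight
$$\Bigl|\prod_i\frac{1-x_i^2}{(1-t_1x_i)(1-t_2x_i)}\prod_{i<j}\frac{(1-x_ix_j)(1-x_i/x_j)}{(1-qx_ix_j)(1-qx_i/x_j)}\Bigr|^2 .$$

We use six specializations. The column for $\vartheta$ follows from $(y^2;q)=(y;q)(-y;q)(qy^2;q^2)$.

| case | $(t_1,t_2)$ | $u(x)$ | $\vartheta(y)$ | model |
|---|---|---|---|---|
| $B$, integer | $(q,-1)$ | $1$ | $(1+y)(qy^2;q^2)$ | even, $\gamma=1$ |
| $B$, spin | $(q,0)$ | $x^{1/2}+x^{-1/2}$ | $(1+y)(y;q)(qy^2;q^2)$ | free, $\gamma=1$ |
| $C$ | $(\sqrt q,-\sqrt q)$ | $1$ | $(y^2;q^2)$ | even, $q^{-\lvert\nu\rvert/2}f$ |
| $D$, spin | $(1,0)$ | $x^{1/2}+x^{-1/2}$ | $(y;q)(qy^2;q^2)$ | free, $\gamma=0$ |
| $D$, integer | $(1,-1)$ | $1$ | $(qy^2;q^2)$ | even, $\gamma=0$ or $2$ |
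| $D$, difference | $(0,0)$ | $x-x^{-1}$ | $(y^2;q)$ | closed, $\gamma=0$ |

In each line, the weight for $H$ is $\prod_i|u(x_i)|^2$ times the Hall–Littlewood weight of $\mathfrak g$. Since $K_{\bar\lambda\bar\mu}=K_{\lambda\mu}$ in type $D$, we take $\lambda_m,\mu_m\ge0$ and determine both $K_{\lambda\mu}$ and $K_{\bar\lambda\mu}$.

Consider the first five lines. By triangularity and orthogonality, $\prod_iu(x_i)\,H_{\mu^\circ}$ equals $\mathsf P_\mu$, except in type $D$ with $\mu_m>0$, where it equals $\mathsf P_\mu+\mathsf P_{\bar\mu}$. Hence
$$H_{\lambda^\circ}(x;0)=\sum_\mu\tilde K_{\lambda\mu}H_{\mu^\circ}(x;q).$$
Here $\tilde K_{\lambda\mu}=K_{\lambda\mu}+K_{\bar\lambda\mu}$ in type $D$ with $\lambda_m>0$, and $\tilde K_{\lambda\mu}=K_{\lambda\mu}$ otherwise. The left side of (3) does not depend on $q$, so
$$Q_{\mu^*}(y;q)=\sum_\lambda\tilde K_{\lambda\mu}\,Q_{\lambda^*}(y;0).\tag{4}$$

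The partition $\mu^*$ is conjugate to $(k_1,\dots,k_m)$. Multiply (4) by $\prod_j(y_j^{1/2}+y_j^{-1/2})$ if $\gamma=1$. Corollary 9 then identifies the left side with $\tilde F$, or with $q^{-|\nu|/2}f$ in type $C$. When $\gamma=2$, the first pair serves as the prefix.

On the right side, orthogonality of characters shows that the term indexed by $\lambda$ becomes the irreducible character with highest weight $\hat\lambda$. The one exception is for $D_N$ with $\hat\lambda\ne\sigma\hat\lambda$, where it becomes $\chi_{\hat\lambda}+\chi_{\sigma\hat\lambda}$. Thus $\tilde K_{\lambda\mu}$ is the coefficient of the character with highest weight $\hat\lambda$, and Proposition 6 computes it.

**Types $B$ and $C$.** This coefficient is exactly the sum in Theorem A. For integer weights in type $B$, the terms $F$ and $\sigma F$ supply the two signs of the last coordinate allowed by (T3).

**Type $D$, spin weights.** The weight $\lambda-\bar\lambda$ is not in the root lattice. So exactly one of $\lambda-\mu$ and $\bar\lambda-\mu$ is in it. The other term of $\tilde K_{\lambda\mu}$ vanishes, and the theorem follows.

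**Type $D$, integer weights.** Let $G(\eta)$ be the sum of $q^{\operatorname{ch}}$ over the arrays of weight $\eta$ in Proposition 6(a). Note that $\hat\lambda=\sigma\hat\lambda$ if and only if $\lambda_m>0$.

Suppose first that $\mu_m=0$, and take $\gamma=2$. Conditions (T1), (T2) and (T4) force $c_1=c_2=(+,\dots,+)$. We have $\tilde K_{\lambda\mu}=G(\hat\lambda)+G(\sigma\hat\lambda)$. If $\lambda_m=0$, this is the theorem. If $\lambda_m>0$, then $K_{\lambda\mu}=K_{\bar\lambda\mu}$, so both equal $G(\hat\lambda)$, as required.

Now suppose that $\mu_m>0$, and take $\gamma=0$. Then $k_1<N$, the map $\sigma$ preserves charge, and $\tilde K_{\lambda\mu}=G(\hat\lambda)$. The first part of (T4) selects one array from each $\sigma$-orbit. This proves the theorem if $\lambda_m=0$.

If also $\lambda_m>0$, then
$$K_{\lambda\mu}+K_{\bar\lambda\mu}=G_0+2G_+ .$$
Here $G_0$ counts, by charge, the arrays whose last column is zero, and $G_+$ counts those in which the first nonzero entry of that column is $+$. Deleting a zero last column gives exactly the dominant arrays of the closed mode with $N-1$ columns. Charge is preserved, because no gate is odd.

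Use the last line of the table, with $N-1$ in place of $N$. There $\prod_iu(x_i)\,H_{\mu-(1^m)}=\mathsf P_\mu-\mathsf P_{\bar\mu}$. The argument leading to (4) gives
$$K_{\lambda\mu}-K_{\bar\lambda\mu}=G_0 .$$
Therefore $K_{\lambda\mu}=G_0+G_+$ and $K_{\bar\lambda\mu}=G_+$, as (T4) prescribes. This completes the proof of Theorem A. ∎

## 7. Kostant partitions in arbitrary type

The formula proposed in [LLS] keeps a Kostant partition when its string lengths are bounded by the coordinates of $\lambda$. A formula of this shape exists in every type. The following is an existence statement only, and it does not prove the specific conjectures of [LLS].

**Theorem B.** *For every semisimple $\mathfrak g$ there is a map $\varepsilon$ from Kostant partitions to dominant weights with the following property. For all dominant $\lambda,\mu$, the polynomial $K_{\lambda\mu}(q)$ counts, by number of parts, the Kostant partitions $\mathbf p$ of $\lambda-\mu$ for which $\lambda-\varepsilon(\mathbf p)$ is dominant.*

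*Proof.* In this proof the roots $\alpha_i$ and fundamental weights $\varpi_i$ are those of $\mathfrak g$. Fix $\beta$ in the root lattice and $d\ge0$. The weights $\lambda$ and $\mu=\lambda-\beta$ are both dominant exactly when $\lambda-\lambda_0$ is dominant, where $\lambda_0=\sum_i\max(0,\langle\beta,\alpha_i^\vee\rangle)\varpi_i$.

For such $\lambda$, let $\kappa(\lambda)$ be the coefficient of $q^d$ in $K_{\lambda\mu}$. Let $I$ be the support of $\lambda-\lambda_0$, and put $\varpi_J=\sum_{j\in J}\varpi_j$. We claim that
$$c(\lambda):=\sum_{J\subseteq I}(-1)^{|J|}\kappa(\lambda-\varpi_J)\ge0 .$$

By Broer's vanishing theorem [Br], for dominant $\mu$ the weight space $H^j(\mathfrak n,V_\lambda\otimes S^d\mathfrak n^*)_\mu$ is zero for $j>0$, and has dimension $\kappa(\lambda)$ for $j=0$.

The ring $\bigoplus_\lambda V_\lambda$ is free over the polynomial ring generated by the highest weight vectors $p_i\in V_{\varpi_i}$. Indeed, $V_\lambda$ has a basis of dual canonical basis elements $b$ with $\varepsilon_i^*(b)\le\langle\lambda,\alpha_i^\vee\rangle$ for all $i$, and $p_i$ acts by inclusion [Kas]. So the Koszul complex of $(p_i)_{i\in I}$, with term $\bigoplus_{|J|=j}V_{\lambda-\varpi_J}\otimes\mathbb C_{\varpi_J}$ in degree $-j$, resolves a $\mathfrak b$-module.

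Apply the left exact functor $H^0(\mathfrak n,-\otimes S^d\mathfrak n^*)_\mu$. All terms are acyclic for it, so the resulting complex has cohomology only in degree $0$. Its Euler characteristic is $c(\lambda)$, which proves the claim.

By Möbius inversion, $\kappa(\lambda)$ is the sum of $c(\lambda')$ over all $\lambda'$ with $\lambda-\lambda'$ and $\lambda'-\lambda_0$ dominant. For $\lambda$ deep in the dominant chamber, $\kappa(\lambda)$ is the number of Kostant partitions of $\beta$ with $d$ parts. So we can assign the value $\varepsilon=\lambda'$ to exactly $c(\lambda')$ of these partitions, for each $\lambda'$. ∎
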